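# Minimal central sections of the regular simplex in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $k$, the smallest $k$-dimensional sections of the regular simplex through its centroid are exactly those parallel to a $k$-face. This was known for hyperplanes, by a recent theorem of Ambrus and Gárgyán. We also prove a quadratic stability estimate with an absolute constant, and we extend Tang's bound $1/e$ for sums of exponential random variables to marginals of every dimension.

## 1. Known and new results

Let $N=n+1$, $\mathbf 1=(1,\dots,1)\in\mathbb R^N$ and $\Delta_n=\operatorname{conv}(e_1,\dots,e_N)$. A section of $\Delta_n$ is *central* if it contains the centroid $\mathbf 1/N$.

### Previous work

Webb [We] found the largest central hyperplane sections. The smallest were long conjectured to be parallel to a facet. Brzezinski [Br] proved this up to a factor of about $1.27$. Tang [Ta] proved it up to a factor $1-o(1)$, by showing that a weighted sum of independent centred exponential variables with total variance one has density at least $1/e$ at zero. In September 2026, Ambrus and Gárgyán [AG] proved the hyperplane conjecture, with its equality cases, by analysing critical normal vectors.

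For sections of general dimension $k$, the bounds I know are far from sharp. Vaaler's cube theorem [Va] gives a bound that loses a factor of about $(2/e)^k$. The estimate of Barvinok and Rudelson [BR] loses a factor exponential in the codimension. The case $k=1$ is elementary. For $k=2$, Filliman [Fi] indicated that the minimisers should be equilateral triangles, on the basis of criticality conditions later shown to fail in general (see [AG, §1.1]).

### New results

Write $P_F$ for the orthogonal projection onto a subspace $F$, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the Hilbert–Schmidt norm. For a set $J$ of $k+1$ indices, let
$$F_J=\Big\{y\in\mathbb R^N:\ \sum_i y_i=0,\ \ y_i=0\text{ for }i\notin J\Big\}.$$
These are the direction spaces of the $k$-faces of $\Delta_n$. For a $k$-dimensional subspace $F$, put
$$d(F)=\min_{J}\|P_F-P_{F_J}\|.$$

**Theorem 1.** *Let $1\le k\le n$ and let $F\subset\mathbf 1^\perp$ be a $k$-dimensional subspace. Then*
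$$\operatorname{vol}_k\Big(\Delta_n\cap\big(\tfrac1N\mathbf 1+F\big)\Big)\ \ge\ \frac{\sqrt{k+1}}{k!}\Big(\frac{k+1}{n+1}\Big)^{k}\exp\Big(\frac{d(F)^2}{2100}\Big).$$
*Equality holds for $F=F_J$. Hence the central $k$-sections of least volume are exactly those parallel to a $k$-face.*

The theorem of [AG] is the case $k=n-1$ without the exponential factor, together with its equality statement. To my knowledge, the sharp bound is new for $2\le k\le n-2$, and the stability estimate is new even for hyperplanes. The exponent $2$ of $d(F)$ cannot be lowered, because the volume is a smooth function of $F$ near its minimum $F_J$.

We prove a more general statement, in which $F$ need not be orthogonal to $\mathbf 1$. Set
$$\Omega_F=(\mathbf 1+F)\cap(0,\infty)^N,\qquad c_k=\frac{(k+1)^{k+1/2}}{k!}.$$

**Theorem 2.** *For every subspace $F\subset\mathbb R^N$ of dimension $k$, with $1\le k<N$,*
$$\operatorname{vol}_k(\Omega_F)\ge c_k\exp\big(d(F)^2/2100\big).$$

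If $F\perp\mathbf 1$, the section in Theorem 1 is the closure of $\frac1N\Omega_F$. Also, $\Omega_{F_J}$ is a copy of the relative interior of $(k+1)\Delta_k$, which has volume $c_k$. So Theorem 2 implies Theorem 1.

The main ingredient is a weighted inequality. Define the Stirling remainder $\mu$ and a function $g$ by
$$\mu(x)=\log\Gamma(x)-\big(x-\tfrac12\big)\log x+x-\tfrac12\log 2\pi,\qquad g(t)=\mu(1)-\mu(1+t).$$
Direct substitution gives
$$\mu(1)=1-\tfrac12\log2\pi,\qquad g(0)=0,\qquad e^{k+g(k)}=c_k.\tag{1}$$
Call a positive semidefinite $N\times N$ matrix $Z$ *admissible for $F$* if $Z$ vanishes on $F$ and $Z_{ii}\le (P_F)_{ii}$ for all $i$. The zero matrix is always admissible.

**Theorem 3.** *Let $F\subset\mathbb R^N$ have dimension $k$, with $1\le k<N$, and let $Z$ be admissible for $F$. For every $\theta\in\mathbb R^N$,*
$$\int_{\Omega_F}e^{-\langle\theta,\,s-\mathbf 1\rangle}\,ds\ \ge\ \exp\big(k+\operatorname{tr}g(Z)\big).$$

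Here $ds$ is $k$-dimensional volume, and the integral may be infinite. The case $m=1$ of the following corollary is Tang's probabilistic theorem.

**Corollary 4.** *Let $Y_1,\dots,Y_N$ be independent standard exponential variables. Let $1\le m<N$, and let $u_1,\dots,u_N\in\mathbb R^m$ satisfy $\sum_i u_iu_i^T=I_m$. Then the density of $\sum_i(Y_i-1)u_i$ at $0$ is at least $e^{-m}$. This is sharp.*

The proofs do not use the results of [Ta] or [AG]. We fibre the orthant over $\Omega_F$ by orbits of a group of positive diagonal matrices, and bound the exponential measure of each fibre from above by the Brascamp–Lieb inequality. Since the total mass is one, the base $\Omega_F$ must be large.

The fibration comes from Birch's theorem [Bi]. The use of Brascamp–Lieb for sections goes back to Ball [Ba], who obtained upper bounds with it. Section 4 uses Vaidya's volumetric centre [Vd].

## 2. Tools

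**The Brascamp–Lieb inequality** ([BL], in the form of [Ba]). *Let $\omega_i\in\mathbb R^m$ be unit vectors and $\alpha_i>0$, with $\sum_i\alpha_i\omega_i\omega_i^T=I_m$. For integrable $f_i:\mathbb R\to[0,\infty)$,*
$$\int_{\mathbb R^m}\prod_i f_i(\langle\omega_i,\xi\rangle)^{\alpha_i}\,d\xi\le\prod_i\Big(\int_{\mathbb R}f_i\Big)^{\alpha_i}.$$

**Klein's inequality.** If $h$ is concave and differentiable on $(0,\infty)$, and $L,C$ are positive definite, then
$$\operatorname{tr}h(L)\le\operatorname{tr}h(C)+\operatorname{tr}\big(h'(C)(L-C)\big).\tag{2}$$
To see this, take orthonormal eigenbases $Lv_j=\lambda_jv_j$ and $Cw_l=\kappa_lw_l$. Then sum the inequalities $h(\lambda_j)\le h(\kappa_l)+h'(\kappa_l)(\lambda_j-\kappa_l)$ with weights $\langle v_j,w_l\rangle^2$.

**Lemma 5.** *Let $\vartheta(w)=e^w-1-w\ge0$.*

*(a) For $p>0$ and $a\in\mathbb R$,*
$$\int_{\mathbb R}\exp\big(-\vartheta(a+\sqrt p\,r)/p\big)\,dr=\sqrt{2\pi}\,e^{\mu(1/p)}.$$

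*(b) The function $\varphi(p)=p\,\mu(1/p)$, with $\varphi(0)=0$, is convex on $[0,\infty)$.*

*(c) The function $h(x)=\frac12\log x+\mu(x)$ is concave on $(0,\infty)$.*

*(d) For $t\ge0$, we have $\frac1{13}\le(1+t)^2g'(t)\le\frac1{12}$.*

*Proof.* (a) With $x=1/p$, the integral equals
$$\sqrt x\int_{\mathbb R} e^{-x\vartheta(w)}\,dw=\sqrt x\,e^xx^{-x}\Gamma(x)=\sqrt{2\pi}\,e^{\mu(x)}.$$

(b) Binet's formula [WW, §12.32] states that
$$-\mu'(x)=\int_0^\infty\frac{2r\,dr}{(r^2+x^2)(e^{2\pi r}-1)}.\tag{3}$$
So $\mu''\ge0$, and $\varphi''(p)=p^{-3}\mu''(1/p)\ge0$. Since $\mu(x)\to0$ as $x\to\infty$, the function $\varphi$ is continuous at $0$.

(c) From $(\log\Gamma)''(x)=\sum_{j\ge0}(x+j)^{-2}$ we get $h''(x)=\sum_{j\ge1}(x+j)^{-2}-1/x<0$.

(d) By (3), $-x^2\mu'(x)$ increases with $x$. Its value at $x=1$ is $\gamma-\frac12=0.0772\ldots>\frac1{13}$, where $\gamma$ is Euler's constant. Its limit at infinity is $\int_0^\infty 2r(e^{2\pi r}-1)^{-1}dr=\frac1{12}$. ∎

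## 3. Proof of Theorem 3

Put $m=N-k$ and $\Omega=\Omega_F$. Let $A$ and $U$ be matrices whose columns are orthonormal bases of $F$ and $F^\perp$ respectively. Let $u_1,\dots,u_N\in\mathbb R^m$ be the rows of $U$. Then
$$\sum_iu_iu_i^T=I_m,\qquad |u_i|^2=1-(P_F)_{ii}.$$
For $s\in\Omega$, put $S=\operatorname{diag}(s)$ and
$$M(s)=U^TSU=\sum_i s_iu_iu_i^T.$$
This matrix is positive definite.

**Step 1: a change of variables.** Fix $\theta\in\mathbb R^N$ and define
$$T:\Omega\times\mathbb R^m\to\mathbb R^N,\qquad T(s,\zeta)=\log s+\theta+U\zeta,$$
with the logarithm taken coordinatewise.

The map $T$ is a bijection. Indeed, $T(s,\zeta)=x$ forces $s_i=e^{x_i-\theta_i-\langle u_i,\zeta\rangle}$. This vector $s$ lies in $\Omega$ if and only if $\sum_i(s_i-1)u_i=0$. That is the critical point equation of
$$\zeta\mapsto\sum_i\big(e^{x_i-\theta_i-\langle u_i,\zeta\rangle}+\langle u_i,\zeta\rangle\big).$$
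Since the $u_i$ span $\mathbb R^m$, this function is strictly convex and tends to $+\infty$ at infinity. So it has exactly one critical point.

The absolute Jacobian of $T$ is $|\det[S^{-1}A,\ U]|=|\det[A,\ SU]|/\prod_is_i$. Multiplying $[A,\ SU]$ on the left by the orthogonal matrix $[A,\ U]^T$ gives a block triangular matrix with diagonal blocks $I_k$ and $M(s)$. So the absolute Jacobian is $\det M(s)/\prod_is_i>0$.

Write $w=\theta+U\zeta$. Since $s-\mathbf 1\perp U\zeta$,
$$\sum_i(w_i-s_ie^{w_i})=-N-\langle\theta+\mathbf 1,s-\mathbf 1\rangle-\sum_is_i\vartheta(w_i).$$
Substituting $x=T(s,\zeta)$ in $1=\int_{\mathbb R^N}\exp\sum_i(x_i-e^{x_i})\,dx$ therefore gives
$$e^N=\int_\Omega e^{-\langle\theta+\mathbf 1,\,s-\mathbf 1\rangle}\det M(s)\,K(s)\,ds,\tag{4}$$
where
$$K(s)=\int_{\mathbb R^m}\exp\Big(-\sum_is_i\,\vartheta\big(\theta_i+\langle u_i,\zeta\rangle\big)\Big)d\zeta .$$

**Step 2: the integral over a fibre.** Fix $s$, and write $M=M(s)$ and $p_i=u_i^TM^{-1}u_i$. An index with $u_i=0$ contributes a factor at most $1$ to $K(s)$, and we discard that factor. For the other indices, put
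$$\omega_i=\frac{M^{-1/2}u_i}{\sqrt{p_i}},\qquad\alpha_i=s_ip_i,\qquad f_i(r)=\exp\big(-\vartheta(\theta_i+\sqrt{p_i}\,r)/p_i\big).$$
Then $|\omega_i|=1$ and $\sum_i\alpha_i\omega_i\omega_i^T=I_m$, so $\sum_i\alpha_i=m$. Substitute $\zeta=M^{-1/2}\xi$. The Brascamp–Lieb inequality and Lemma 5(a) give
$$K(s)\le(2\pi)^{m/2}(\det M)^{-1/2}\exp\sum_is_i\varphi(p_i).\tag{5}$$
The right side does not depend on $\theta$.

**Step 3: a spectral bound.** Let $C=I_m+U^TZU$ and $b_i=C^{1/2}u_i$. Since $Z$ is symmetric and vanishes on $F$, we have $Z=UU^TZUU^T$. Admissibility then gives
$$|b_i|^2=|u_i|^2+Z_{ii}\le1.$$
Put
$$L=\sum_is_ib_ib_i^T=C^{1/2}MC^{1/2},$$
and take an orthonormal eigenbasis $Lv_j=\lambda_jv_j$. Then
$$p_i=b_i^TL^{-1}b_i=\sum_j\langle b_i,v_j\rangle^2\lambda_j^{-1}.$$
The weights $\langle b_i,v_j\rangle^2$ sum over $j$ to at most $1$. Since $\varphi$ is convex and $\varphi(0)=0$,
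$$\sum_is_i\varphi(p_i)\le\sum_j\varphi(1/\lambda_j)\sum_is_i\langle b_i,v_j\rangle^2=\sum_j\lambda_j\varphi(1/\lambda_j)=\operatorname{tr}\mu(L).$$
Combining this with (5) and $\det M=\det L/\det C$, we obtain
$$\det M(s)\,K(s)\le(2\pi)^{m/2}(\det C)^{-1/2}\exp\operatorname{tr}h(L).\tag{6}$$

**Step 4: linearisation.** We have $L-C=\sum_i(s_i-1)b_ib_i^T$. Define $\ell\in\mathbb R^N$ by $\ell_i=b_i^Th'(C)b_i$. This vector depends on neither $s$ nor $\theta$. By (2), Lemma 5(c) and (6),
$$\det M(s)\,K(s)\le(2\pi)^{m/2}\exp\big(\operatorname{tr}\mu(C)+\langle\ell,s-\mathbf 1\rangle\big).$$
Inserting this in (4) gives
$$\int_\Omega e^{-\langle\theta+\mathbf 1-\ell,\,s-\mathbf 1\rangle}ds\ \ge\ \exp\Big(N-\frac m2\log2\pi-\operatorname{tr}\mu(C)\Big).$$
By (1), the exponent on the right is $k+m\mu(1)-\operatorname{tr}\mu(C)$. This equals $k+\operatorname{tr}g(Z)$, because $Z$ and $C-I_m$ have the same nonzero eigenvalues. As $\theta$ ranges over $\mathbb R^N$, so does $\theta+\mathbf 1-\ell$. ∎

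**Proof of Corollary 4.** Let $F=\{y:\sum_iy_iu_i=0\}$, which has dimension $k=N-m$. The density is log-concave, hence continuous near its mean $0$. Its value there is $\int_{\Omega_F}e^{-\sum_i s_i}ds$. Theorem 3 with $\theta=\mathbf 1$ and $Z=0$ bounds this below by $e^{-N}e^k=e^{-m}$. Equality holds if $u_i=e_i$ for $i\le m$ and $u_i=0$ otherwise. ∎

## 4. Reduction to balanced subspaces

Call a subspace $G\subset\mathbb R^N$ *balanced* if the vector $\sigma$ with coordinates $\sigma_i=(P_G)_{ii}$ is orthogonal to $G$.

**Lemma 6.** *If $\dim F=k\ge1$ and $\Omega_F$ is bounded, then there are a balanced $k$-dimensional subspace $G$ and $\varepsilon\ge0$ such that*
$$\operatorname{vol}_k(\Omega_F)=e^\varepsilon\operatorname{vol}_k(\Omega_G),\qquad\|P_F-P_G\|^2\le4\varepsilon .$$

*Proof.* With $A$ and $S$ as in Section 3, consider the volumetric barrier
$$V(s)=\tfrac12\log\det(A^TS^{-2}A),\qquad s\in\Omega_F.$$
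Since $\Omega_F$ is bounded, the eigenvalues of $A^TS^{-2}A$ are bounded away from zero. As $s$ approaches a relative boundary point, some coordinate $s_i$ tends to $0$. The $i$th row of $A$ is nonzero, since otherwise $s_i\equiv1$. Hence the trace of $A^TS^{-2}A$ tends to infinity, and so does $V(s)$. Thus $V$ attains its minimum at some $z\in\Omega_F$.

Put $D=\operatorname{diag}(z)$ and $G=D^{-1}F$. Then
$$P_G=D^{-1}A(A^TD^{-2}A)^{-1}A^TD^{-1}.$$
Let $\sigma$ be the diagonal of $P_G$. The derivative of $V$ at $z$ in a direction $y\in F$ is $-\sum_i\sigma_iy_i/z_i$. It vanishes, so $G$ is balanced.

Since $z+F=\mathbf 1+F$, we have $\Omega_F=D\,\Omega_G$. Let the columns of $B$ be an orthonormal basis of $G$. The volume identity then holds with
$$\varepsilon=\tfrac12\log\det(B^TD^2B).$$

The columns of $DB(B^TD^2B)^{-1/2}$ are an orthonormal basis of $F$. Let $\kappa_1,\dots,\kappa_k>0$ be the singular values of $B^TDB(B^TD^2B)^{-1/2}$. Then $\operatorname{tr}(P_FP_G)=\sum_j\kappa_j^2$, so
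$$\|P_F-P_G\|^2=2\sum_j(1-\kappa_j^2)\le-4\sum_j\log\kappa_j=4\varepsilon-4\log\det(B^TDB).$$

It remains to show that $\log\det(B^TDB)\ge0$. Choose $B$ so that $B^TDB$ is diagonal. By concavity of the logarithm,
$$\log\det(B^TDB)=\sum_j\log\sum_iB_{ij}^2z_i\ \ge\ \sum_i\sigma_i\log z_i\ \ge\ \sum_i\sigma_i\frac{z_i-1}{z_i}=0.$$
The last equality holds because $D^{-1}(z-\mathbf 1)\in G$. This proves the distance bound, and with it $\varepsilon\ge0$. ∎

## 5. Balanced subspaces

**Proposition 7.** *If $G$ is balanced and $2\le k=\dim G<N$, then*
$$\operatorname{vol}_k(\Omega_G)\ge c_k\exp\big(d(G)^2/2080\big).$$

*Proof.* Write $P=P_G$ and $\sigma_i=P_{ii}$, so that $\sum_i\sigma_i=k$. Define $\rho\in(0,1)$ by $\rho^2/(1-\rho)=|\sigma|^2$, and put
$$\tau=1-\rho,\qquad x=\sigma/\rho,\qquad t=\rho/\tau.$$
Then $|x|^2=1/\tau=1+t$ and $\rho|x|^2=t$.

Since $G$ is balanced, $Px=0$. Therefore
$$Q=I-P-\tau xx^T$$
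is the orthogonal projection onto $(G+\mathbb Rx)^\perp$. Its diagonal entries are
$$q_i=1-x_i(\rho+\tau x_i)=(1-x_i)(1+\tau x_i).\tag{7}$$
As $q_i\ge0$, we have $0\le x_i\le1$. Hence
$$\delta:=k-t=\rho\sum_ix_i(1-x_i)\ge0.$$
We will show that
$$\operatorname{vol}_k(\Omega_G)\ge c_ke^{\delta/156}\qquad\text{and}\qquad d(G)^2\le\tfrac{40}3\,\delta.\tag{8}$$
These imply the proposition, since $156\cdot\frac{40}{3}=2080$.

**An admissible matrix.** Let $W=Q\operatorname{diag}(\sigma)Q$ and
$$Z=\rho\,xx^T+\tfrac49W.$$
This matrix is positive semidefinite and vanishes on $G$. Using $\sigma_j\le\rho$, the identity $\sum_{j\ne i}Q_{ij}^2=q_i(1-q_i)$, and (7), we get
$$W_{ii}=\sum_j\sigma_jQ_{ij}^2\le\sigma_iq_i^2+\rho q_i(1-q_i)=\sigma_iq_i(q_i+\rho+\tau x_i).$$
Again by (7), $q_i\le(1-x_i)(1+x_i)$ and
$$q_i+\rho+\tau x_i=1+(1-x_i)(\rho+\tau x_i)\le2-x_i.$$
Since $(1+x_i)(2-x_i)\le\frac94$, it follows that $W_{ii}\le\frac94\sigma_i(1-x_i)$. Thus
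$$Z_{ii}\le\sigma_ix_i+\sigma_i(1-x_i)=\sigma_i,$$
and $Z$ is admissible for $G$.

**The volume bound.** The two summands of $Z$ have orthogonal ranges, and the first has the single nonzero eigenvalue $t$. The eigenvalues of $W$ lie in $[0,\rho]$, and
$$\operatorname{tr}W=\sum_i\sigma_iq_i\ge\sum_i\sigma_i(1-x_i)=\delta.$$
Integrating Lemma 5(d) gives $g(\lambda)\ge\lambda/(13(1+\lambda))$ for $\lambda\ge0$. Hence
$$\operatorname{tr}g\big(\tfrac49W\big)\ge\frac{4\delta}{117(1+4\rho/9)}\ge\frac{4\delta}{117}\Big(1-\frac{4\rho}9\Big).$$
The upper bound in Lemma 5(d), with $k\ge2$, gives
$$g(k)-g(t)\le\frac{k-t}{12(1+t)(1+k)}\le\frac{(1-\rho)\delta}{36}.$$
Therefore
$$\operatorname{tr}g(Z)-g(k)\ge\delta\Big[\frac4{117}-\frac1{36}+\rho\Big(\frac1{36}-\frac{16}{1053}\Big)\Big]\ge\frac\delta{156}.$$
Theorem 3 with $\theta=0$, together with (1), proves the first inequality in (8).

**The distance bound.** Put $r_i=1-q_i=\rho x_i+\tau x_i^2$. Then $\sigma_i\le r_i\le x_i\le1$ and $\sum_ir_i=k+1$. Let $J$ index the $k+1$ largest of the $r_i$, and set
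$$\eta=\sum_{i\in J}(1-r_i)=\sum_{i\notin J}r_i,\qquad r_*=\min_{i\in J}r_i.$$
Since $1-r_i=q_i\le2(1-x_i)$,
$$\eta=r_*\eta+(1-r_*)\eta\le\sum_ir_i(1-r_i)\le2\delta+2\tau\sum_ix_i^2(1-x_i).$$
The quantity $\tau\sum_ix_i^2(1-x_i)$ is at most $\tau|x|^2=1$. It is also at most $\tau\sum_ix_i(1-x_i)=\delta/t$. Since $t+\delta=k\ge2$, either $\delta\ge1$ or $t\ge1$. In both cases the quantity is at most $\delta$, and so $\eta\le4\delta$.

Let $\mathbf 1_J$ be the indicator vector of $J$. Using $Px=0$ and $|x|^2=1+t\le k+1$,
$$|P\mathbf 1_J|^2\le|\mathbf 1_J-x|^2\le2(k+1)-2\sum_{i\in J}x_i\le2\eta.$$
Finally, $P_{F_J}=\operatorname{diag}(\mathbf 1_J)-\mathbf 1_J\mathbf 1_J^T/(k+1)$, so
$$\|P-P_{F_J}\|^2=2\sum_{i\notin J}\sigma_i+\frac{2|P\mathbf 1_J|^2}{k+1}\le2\eta+\frac43\eta\le\frac{40}3\delta .$$
This is the second inequality in (8). ∎

## 6. Proof of Theorem 2

If the relatively open convex set $\Omega_F$ is unbounded, its volume is infinite. So assume it is bounded.

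Suppose $k\ge2$, and take $G$ and $\varepsilon$ from Lemma 6. By the triangle and Cauchy–Schwarz inequalities,
$$d(F)^2\le\big(2\sqrt\varepsilon+d(G)\big)^2\le2084\Big(\varepsilon+\frac{d(G)^2}{2080}\Big).$$
Proposition 7 now gives
$$\operatorname{vol}_k(\Omega_F)\ge c_k\exp\Big(\varepsilon+\frac{d(G)^2}{2080}\Big)\ge c_k\exp\Big(\frac{d(F)^2}{2100}\Big).$$

Suppose $k=1$, and write $F=\mathbb Rw$ with $|w|=1$. Put $a=\max_iw_i$ and $b=-\min_iw_i$. Both are positive, by boundedness. Let $J$ consist of two indices where these extremes are attained. The angle $\phi$ between $F$ and $F_J$ satisfies $\cos\phi=(a+b)/\sqrt2$, and $d(F)^2\le2\sin^2\phi$. Since $c_1=2\sqrt2$,
$$\operatorname{vol}_1(\Omega_F)=\frac1a+\frac1b\ge\frac4{a+b}=\frac{c_1}{\cos\phi}\ge c_1e^{(\sin^2\phi)/2}\ge c_1e^{d(F)^2/4}.$$
This proves Theorem 2, and hence Theorem 1. ∎

## 7. Two further consequences

**The sharp Barvinok–Rudelson lower bound.** Let $H$ be an $m\times N$ matrix of rank $m<N$. Suppose that $\Pi=\{x\ge0:Hx=b\}$ is bounded and contains a point with all coordinates positive. Let $z$ maximise $\prod_ix_i$ on $\Pi$, let $D=\operatorname{diag}(z)$, and put
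$$\mathcal E=e^N\det D\,\sqrt{\frac{\det HH^T}{\det HD^2H^T}}.$$
Barvinok and Rudelson [BR, Theorem 2.2] proved that
$$e^{-O(\sqrt m\log^4(m+1))}(2\pi e)^{-m/2}\le\frac{\operatorname{vol}\Pi}{\mathcal E}\le(1.183)^m .$$
For $F=\ker(HD)$ we have $\Pi=D\,\overline{\Omega_F}$, and $D$ multiplies volumes on $F$ by $e^{-N}\mathcal E$. Theorem 2 and (1) therefore give
$$\frac{\operatorname{vol}\Pi}{\mathcal E}\ge e^{-N}c_{N-m}>e^{-m}.$$
The first inequality is sharp for all $N$ and $m$, as $\Pi=\overline{\Omega_{F_J}}$ shows. Their approximation factor, $4.89^m$ for large $m$, improves to $3.22^m$ for all $m$.

**Theorem 3 contains Vaaler's cube theorem.** Let $E\subset\mathbb R^n$ be a $k$-dimensional subspace, and let $F=\{(y,-y):y\in E\}\subset\mathbb R^{2n}$. The orthogonal projection $Z$ onto $\{(y,y):y\in E\}$ is admissible for $F$. Hence
$$2^{k/2}\operatorname{vol}_k\big(E\cap[-1,1]^n\big)=\operatorname{vol}_k(\Omega_F)\ge e^{k(1+g(1))}=2^{3k/2}.$$
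This is the inequality $\operatorname{vol}_k(E\cap[-1,1]^n)\ge2^k$ of [Va].
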